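\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\om}{\Omega}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[A parabolic Harnack-type inequality]
{A Harnack-type inequality and the blow up rate for the exponential heat equation in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a ``$\sup+C\inf$'' inequality for the solid fuel ignition model
\[
u_t-\Delta u=e^u\qquad\text{in }\om\times(0,T),\quad \om\subset\R^2,
\]
and use it to show that finite time blow up is always of type I, that is,
$\sup u(\cdot,t)=\log\frac1{T-t}+O(1)$. This holds for the Cauchy problem and for the Dirichlet problem in any smooth bounded domain, with no symmetry, monotonicity or convexity assumptions. For the Dirichlet problem we also show that there is no blow up at the boundary and that nonnegative global solutions obey a universal bound.
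\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the equation
\begin{equation}\label{eq}
u_t-\Delta u=e^u\qquad\text{in }\om\times(0,T),
\end{equation}
where $\om\subset\R^2$ is open and $0<T\le+\infty$. Solutions are classical and satisfy
\begin{equation}\label{low}
u\ge -K\qquad\text{in }\om\times(0,T)
\end{equation}
for some $K\geq0$. When $\om$ is smooth and bounded we also consider the condition
\begin{equation}\label{dir}
u=0\qquad\text{on }\pa\om\times(0,T).
\end{equation}
Equation \eqref{eq} is the Frank-Kamenetskii model of thermal explosion (\cite{BE}). Its steady states solve the Liouville equation. A solution which blows up at $T<+\infty$ is of \emph{type I} if it follows the rate of the ODE $u'=e^u$,
\begin{equation}\label{typeI}
\sup_\om u(\cdot,t)\le\log\frac1{T-t}+C\qquad\text{as }t\to T,
\end{equation}
and of \emph{type II} otherwise. Estimate \eqref{typeI} is the starting point of the asymptotic theory of blow up. It goes back to Friedman and McLeod \cite{FM} for solutions which increase in time. For one-dimensional and radial solutions see \cite{BE}, \cite{HV}, \cite{FP}, \cite{So}. To the best of our knowledge, it has remained open whether \eqref{typeI} holds for all solutions in two dimensions, even in a disc or in $\R^2$. The same goes for a priori bounds of general global solutions; see \cite{F}, \cite{QS} for earlier results on boundedness.

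The picture is much more complete for the nonlinearity $u^p$ with $p$ Sobolev subcritical. Global positive solutions are bounded a priori (\cite{G}), and blow up is of type I (\cite{GK2}, in convex domains). Universal bounds, first found in \cite{FSW}, follow by rescaling from the nonexistence of entire solutions (\cite{PQS}, \cite{Q}). This last argument is not available for \eqref{eq}, because the Liouville bubbles are entire solutions. In this respect \eqref{eq} resembles the Sobolev critical power, for which a concentrating bubble can produce type II blow up (\cite{Sch}).

For steady states, bubbles are controlled by the inequality
\begin{equation}\label{ell}
\sup_{\om'}u+C_1\inf_\om u\le C_2,\qquad \om'\Subset\om.
\end{equation}
It was conjectured in \cite{BM} and proved by Shafrir \cite{S} for $-\Delta u=Ve^u$, and in \cite{BLS} with $C_1=1$ for Lipschitz $V$. Bartolucci, Cosentino and Wu \cite{BCW} recently treated degenerating weights. Following \cite{S}, they differentiate a circular average of $u$ to show that a violation of \eqref{ell} forces blow up with little mass, and they exclude this by a minimal mass lemma. Later elliptic developments include \cite{BC} and \cite{EL}.

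We carry this scheme over to \eqref{eq}. Set $d(x)={\rm dist}(x,\pa\om)$, with $d=+\infty$ if $\om=\R^2$, and read $\log\frac1{T-t}$ as $-\infty$ if $T=+\infty$.

\begin{theorem}\label{T1}
For every $C_1>1$ there is $C_2$, depending only on $C_1$, such that every solution of \eqref{eq}, \eqref{low} satisfies
\begin{equation}\label{main}
u(x,t)\le\max\Big\{\log\frac1{T-t},\ C_1K+2(1+C_1)\log\frac1r\Big\}+C_2
\end{equation}
in $\om\times(0,T)$, where $r=\min\{1,\sqrt t,d(x)\}$.
\end{theorem}

No boundary or initial condition is involved here. Under \eqref{dir} the estimate extends to the boundary.

\begin{theorem}\label{T2}
Let $\om\subset\R^2$ be a smooth bounded domain, $K\ge0$ and $t_*>0$. There are $C,\delta>0$, depending only on $\om,K,t_*$, such that every solution of \eqref{eq}, \eqref{low}, \eqref{dir} satisfies, for $t_*\le t<T$,
\[
\sup_\om u(\cdot,t)\le\log^+\frac1{T-t}+C,\qquad\qquad u(x,t)\le C\quad\text{if }d(x)\le\delta.
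\]
\end{theorem}

In particular, for $t\ge t_*$ all nonnegative global solutions are bounded by one constant, whatever their initial data.

\begin{corollary}\label{Cor}
Let $\om=\R^2$, or let $\om$ be a smooth bounded domain and impose \eqref{dir}. Let $u$ be the maximal solution with initial datum $u_0\in L^\infty(\om)$, and let $T$ be its existence time. Then
\[
\sup_\om u(\cdot,t)\le\log^+\frac1{T-t}+C(\om,\|u_0\|_\infty),\qquad 0<t<T.
\]
Hence finite time blow up is of type I, and global solutions are bounded.
\end{corollary}

Indeed, with $K=\|u_0\|_\infty$, the comparison principle gives \eqref{low}, and also $u\le K+\log2$ for $t\le t_*:=e^{-K}/2$. For $t\geq t_*$ the two theorems apply. If $T<+\infty$, comparison with the ODE gives the matching bound $\sup_\om u(\cdot,t)\ge\log\frac1{T-t}$.

Theorem \ref{T1} is false for $C_1<1$, and both theorems are false in dimension three. We do not decide the case $C_1=1$.

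\medskip

In the proof of Theorem \ref{T1}, the circular average of \cite{S}, \cite{BCW} becomes a Gaussian average in the similarity variables of Giga and Kohn \cite{GK1}. Its derivative is a Gaussian mass, which equals $1$ for the ODE solution and $2$ for a concentrated bubble. Unlike the mass of a disc, this quantity is not monotone in the scale, so it is not enough to find one bubble. We use the Giga--Kohn energy to show that on most scales the solution solves a perturbed elliptic equation. On those scales a minimal mass lemma gives an alternative: either the mass is at least $2-\eps$, or the energy is bounded. The first case produces the term $C_1K$ in \eqref{main}, and the second produces the term $\log\frac1{T-t}$.

\medskip

Section \ref{s2} contains the minimal mass lemma. Theorems \ref{T1} and \ref{T2} are proved in Sections \ref{s3} and \ref{s4}, and their sharpness is examined in Section \ref{s5}. The classical facts that we use are listed in the appendix.

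\section{A Minimal Mass Lemma in similarity variables}\label{s2}

Let $\rho(y)=\frac1{4\pi}e^{-|y|^2/4}$ and $\cL=\Delta-\frac12y\cdot\nabla=\rho^{-1}{\rm div}(\rho\nabla\,\cdot\,)$. Integrals with no domain are over $\R^2$. We write
\[
\|f\|^2=\int |f|^2\rho,\qquad \bar f=\int f\rho,\qquad \rho(A)=\int_A\rho,
\]
so that $\rho(\R^2)=1$. Given a function $U(x,t)$ and a center $(a,t_0)$, put
\begin{equation}\label{sim}
v(y,s)=U(a+e^{-s/2}y,\,t_0-e^{-s}),\qquad w=v-s.
\end{equation}
Wherever $U$ solves \eqref{eq} we have $w_s=\cL w+e^w-1$. For a function $w$ of $y$, define
\begin{gather*}
g[w]=\cL w+e^w-1,\qquad M[w]=\int e^w\rho,\qquad P[w]=\int|y|^2|\nabla w|^2\rho,\\
E[w]=\int\Big(\frac12|\nabla w|^2-e^w+w\Big)\rho.
\end{gather*}
Note that $E[w]\le\frac12\|\nabla w\|^2$. Let $\mathcal W$ be the set of smooth functions on $\R^2$ which are constant outside a compact set.

\begin{lemma}[Minimal Mass Lemma]\label{MM}$\,$
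\begin{itemize}
\item[(i)] For every $\Lambda>0$ and $\eps\in(0,1)$ there is $E_*=E_*(\Lambda,\eps)$ such that, for $w\in\mathcal W$,
\[
\|g[w]\|\le\Lambda\quad\text{and}\quad E[w]>E_*\qquad\Longrightarrow\qquad M[w]>2-\eps.
\]
\item[(ii)] If $w_n\in\mathcal W$ and $\|g[w_n]\|\to0$, then $\|w_n\|\to0$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with the exponential counterpart of the Pohozaev identity of \cite{GK1}. Let $h=\frac12|y|^2-2$. Then ${\rm div}(y\rho)=-h\rho$, $\bar h=0$ and $\|h\|=2$. Integration by parts gives
\[
\int\cL w\,(y\cdot\nabla w)\rho=-\int|\nabla w|^2\rho-\frac12\int h|\nabla w|^2\rho=-\frac14P,
\]
and therefore
\begin{align*}
\int g\,(y\cdot\nabla w)\rho&=-\frac14P+\int he^w\rho-\int(y\cdot\nabla w)\rho,\\
\int g\,h\rho&=\int he^w\rho-\int(y\cdot\nabla w)\rho.
\end{align*}
Subtracting, $\frac14P=\int g\,(h-y\cdot\nabla w)\rho\le\|g\|(2+\sqrt P)$. Hence
\begin{equation}\label{poh}
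P\le16\big(\|g\|+\|g\|^2\big).
\end{equation}

(i) Assume $\|g\|\le\Lambda$ and $M\le2-\eps$. We must bound $E$; constants depend only on $\Lambda,\eps$. Fix $r=r(\eps)\in(0,1)$ with $m_0:=4\pi(2-\eps)e^{r^2/4}<8\pi$, and set $f=-g-1-\frac12y\cdot\nabla w$. By \eqref{poh},
\[
-\Delta w=e^w+f\ \text{ in }B_r,\qquad\|f\|_{L^2(B_r)}\le C,\qquad\int_{B_r}e^w\le m_0.
\]
We claim that $w\le C$ in $B_{r/2}$. This is the usual blow up argument (\cite{LS}, \cite{BCW}). Suppose the claim fails along a sequence $w_n$. Let $y_n$ maximize $w_n(y)+2\log(r-|y|)$ in $B_r$. Then
\[
\delta_n:=e^{-w_n(y_n)/2}\to0,\qquad R_n:=\frac{r-|y_n|}{2\delta_n}\to+\infty.
\]
The functions $W_n(\xi)=w_n(y_n+\delta_n\xi)-w_n(y_n)$ satisfy $W_n(0)=0$, $W_n\le\log4$ in $B_{R_n}$, and
\[
\|\Delta W_n+e^{W_n}\|_{L^2(B_{R_n})}\le C\delta_n.
\]
By Harnack's inequality and elliptic estimates, a subsequence converges locally uniformly to a solution of $-\Delta W=e^W$ in $\R^2$ with $\int e^W\le m_0<8\pi$. This contradicts Lemma \ref{known}(a) and proves the claim.

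Thus $\Delta w$ is bounded in $L^2(B_{r/2})$. Let $c$ be the mean of $w$ on the annulus $B_{r/2}\setminus B_{r/4}$. By \eqref{poh}, $w-c$ is bounded in $H^1$ of this annulus. If $\zeta\in C_c^\infty(B_{r/2})$ equals $1$ on $B_{r/4}$, then $\Delta(\zeta(w-c))$ is bounded in $L^2$. So $\nabla w$ is bounded in $H^1(B_{r/4})$, hence in $L^4(B_{r/4})$. Splitting the integral at $|y|=\delta$, we get
\begin{equation}\label{grad}
\|\nabla w\|^2\le C\delta+\delta^{-2}P,\qquad0<\delta\le r/4.
\end{equation}
With \eqref{poh}, this bounds $E$ from above.

(ii) We have $M[w_n]=1+\int g[w_n]\rho\to1$. So \eqref{grad} applies for large $n$, with $\Lambda=1$ and $\eps=\frac12$. Since $P[w_n]\to0$ by \eqref{poh}, we get $\|\nabla w_n\|\to0$. By Lemma \ref{known}(b), $\|w_n-\bar w_n\|\to0$ and $e^{w_n-\bar w_n}\to1$ in $L^1(B_1)$. For $\varphi\in C_c^\infty(B_1)$,
\[
\int e^{w_n}\varphi\rho=\int(1+g[w_n])\varphi\rho+\int\nabla w_n\cdot\nabla\varphi\,\rho\ \to\ \int\varphi\rho.
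\]
Hence $e^{\bar w_n}\to1$, and (ii) follows.
\end{proof}

We shall also need to know that an almost maximal value of a solution is visible at its own scale.

\begin{lemma}\label{vis}
For every $C_0\ge0$ there is $C_3>1$ with the following property. Let $S=U(a,t_0)>C_3+1$ and
\[
Q=\overline B_{e^{-S/2}}(a)\times[t_0-e^{-S},t_0].
\]
Suppose that $U$ is continuous, that $U\le S+C_0$ in $Q$, and that $U_t-\Delta U=e^U$ at the interior points of $Q$ where $U>0$. Then the function $v$ in \eqref{sim} satisfies
\[
\rho\big(\{v(\cdot,S+1)\ge S-C_3\}\big)\ge1/C_3.
\]
\end{lemma}

\begin{proof}
On $\overline B_1\times[-1,0]$ consider
\[
Z(x,t)=S+C_0+e^{C_0}(1+t)-\max\{1,U(a+e^{-S/2}x,t_0+e^{-S}t)\}\ge0.
\]
Locally, $Z$ is a classical supersolution of the heat equation or the minimum of two such functions. Moreover $Z(0,0)=C_0+e^{C_0}$. Compare $Z$ with the caloric function which equals $Z$ at $t=-1/e$ and vanishes on $\pa B_1$. Since the Dirichlet heat kernel of $B_1$ is positive, we get $\int_{B_{1/2}}Z(x,-1/e)\,dx\le C(C_0)$. So $Z(\cdot,-1/e)\le C_3$ on at least half of $B_{1/2}$, for a suitable $C_3$. At such points $\max\{1,U\}\ge S-C_3>1$, hence $U\geq S-C_3$. They correspond to $y=\sqrt e\,x$ and $s=S+1$, and the lemma follows after enlarging $C_3$.
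\end{proof}

\section{A parabolic ``Sup + C Inf'' estimate}\label{s3}

\begin{proof}[Proof of Theorem \ref{T1}]
The equation is invariant under
\begin{equation}\label{scal}
u\mapsto u(x_0+rx,t_0+r^2t)+2\log r.
\end{equation}
So it suffices to prove that a solution $u\ge-K$ in $B_1\times(-1,T)$, with $K\ge0$ and $T>0$, satisfies
\[
u(0,0)\le\max\{\log(1/T),\,C_1K\}+C_2.
\]
If this fails, there are such $u_n,K_n,T_n$ with
\begin{equation}\label{contra}
u_n(0,0)-C_1K_n\to+\infty,\qquad T_ne^{u_n(0,0)}\to+\infty.
\end{equation}

\emph{Step 1. Normalization.}
Let $\ell(x,t)=\frac12-\max\{|x|,\sqrt{-t}\}$ for $t\le0$. Let $(x_n,t_n)$ maximize $u_n+2(1+C_1)\log\ell$ on $\{\ell>0\}$, and put $r_n=\frac12\ell(x_n,t_n)$. Then $u_n(x_n,t_n)\ge u_n(0,0)$ and
\[
u_n(x_n,t_n)+2(1+C_1)\log r_n\ge u_n(0,0)-2(1+C_1)\log4.
\]
In $B_{r_n}(x_n)\times(t_n-r_n^2,t_n]$ we have $\ell\ge r_n$, hence $u_n\le u_n(x_n,t_n)+C_0$ with $C_0=2(1+C_1)\log2$.

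Apply \eqref{scal} with center $(x_n,t_n)$ and radius $r_n$. This replaces $K_n$ by $K_n-2\log r_n$ and $T_n$ by $(T_n-t_n)/r_n^2$, and it preserves \eqref{contra}. Dropping the index $n$ and writing $S=u(0,0)$, we may therefore assume
\begin{equation}\label{norm}
u\le S+C_0\ \text{ in }B_1\times(-1,0],\qquad S-C_1K\to+\infty,\qquad Te^S\to+\infty.
\end{equation}
Fix $\eps\in(0,\frac14)$ so small that
\begin{equation}\label{eps}
(2-\eps)(1-4\eps)>1+\frac1{C_1}.
\end{equation}
From now on $n$ is large and constants do not depend on $n$.

Take $\chi\in C_c^\infty(B_{3/4})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$, and let $U=\chi u$. In $\R^2\times[-\frac12,0]$ we have $-K\le U\le S+C_0$, so $|U|\le2S$. The error $U_t-\Delta U-e^U$ vanishes for $|x|<\frac12$. By the interior gradient estimate for the heat equation, it is bounded by $Ce^S$.

Define $v,w$ by \eqref{sim} with center $(0,0)$, and write $g(s),M(s),E(s)$ for the quantities attached to $w(\cdot,s)\in\mathcal W$. Since $\rho(\{|y|\ge\frac12e^{s/2}\})=\exp(-e^s/16)$, we have
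\begin{equation}\label{weq}
w_s=g+\cR,\qquad\|\cR(s)\|\le e^{-S}\quad\text{for }s\ge\eps S.
\end{equation}

\emph{Step 2. The average mass is too small.}
The counterpart of the circular average in \cite{S}, \cite{BCW} is
\[
\psi(s)=\int v(y,s)\rho(y)\,dy.
\]
It satisfies $-K\le\psi\le S+C_0$ and $\psi'=M+\int\cR\rho$. By \eqref{norm},
\begin{equation}\label{mass}
\int_{\eps S}^SM\,ds\le S+K+C_0+1\le\Big(1+\frac1{C_1}\Big)S.
\end{equation}

\emph{Step 3. On most scales $g$ is bounded.}
By \eqref{weq}, for $s\geq\eps S$,
\[
E'=-\int g\,w_s\rho\le-\frac12\|g\|^2+e^{-2S}.
\]
At $s=S+1$ we have $w\le C_0$ everywhere. By Lemma \ref{vis}, $w\ge-C$ on a set of $\rho$-measure at least $1/C_3$. Lemma \ref{known}(b) then gives $\bar w\ge-C-C\|\nabla w\|$, and so $E(S+1)\ge-C$. Consequently
\begin{equation}\label{diss}
\int_s^S\|g\|^2\,ds'\le2E(s)+C\qquad\text{for }\eps S\le s\le S.
\end{equation}
Multiplying $v_s=\cL v+e^w+\cR$ by $v\rho$, we get
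\[
\frac12\frac d{ds}\|v\|^2+\|\nabla w\|^2\le2S(M+e^{-S}).
\]
By \eqref{mass}, $\int_{\eps S}^S\|\nabla w\|^2ds\le7S^2$. Thus $2E(s)\le7S/\eps$ for some $s\in[\eps S,2\eps S]$, and \eqref{diss} gives $\int_{2\eps S}^S\|g\|^2ds\le9S/\eps$. With $\Lambda=3/\eps$, it follows that
\begin{equation}\label{bad}
\big|\{s\in[2\eps S,S]:\|g(s)\|>\Lambda\}\big|\le\eps S.
\end{equation}

\emph{Step 4. The energy is large.}
Let $E_*=E_*(\Lambda,\eps)$ be as in Lemma \ref{MM}. We claim that, for large $n$,
\begin{equation}\label{large}
E(s)>E_*\qquad\text{for all }s\in[2\eps S,(1-\eps)S].
\end{equation}
Otherwise \eqref{diss} gives $\int_{(1-\eps)S}^S\|g\|^2ds\le C$ along a subsequence. Let
\[
L=\min\{\eps S,\log(Te^S)\}\to+\infty.
\]
There is $\sigma\in[S-L,S]$ with $\|g(\sigma)\|^2\le C/L$. By Lemma \ref{MM}(ii),
\begin{equation}\label{ode}
\|w(\cdot,\sigma)\|\to0.
\end{equation}
Moreover $\tau:=e^{-\sigma}$ satisfies $\tau\le T$ and $\tau\le e^{-S/2}$. So at time $-\tau$ the solution is close to the ODE solution which blows up at time $0$, and yet it lives beyond time $\tau/2$. We exclude this by Kaplan's argument \cite{K}.

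Let $\Gamma_t$, $p_t$ and $\beta_t$ be as in Lemma \ref{known}(c). For $-\tau\le t<\tau/2$ set
\[
m(t)=\int_{B_{1/2}}(u(x,t)+K)\,p_{\tau/2-t}(x)\,dx-K.
\]
Recall that $u+K\ge0$, and that $\beta:=\beta_{\tau/2-t}$ lies in $[\beta_{3\tau/2},1]$. Green's formula and Jensen's inequality give
\[
m'\ge\int_{B_{1/2}}e^up_{\tau/2-t}\ge\beta\exp\Big(\frac{m+K}\beta-K\Big)\ge\beta_{3\tau/2}\,e^m.
\]
Integrating $(e^{-m})'\le-\beta_{3\tau/2}$ over $(-\tau,\tau/2)$, we find $m(-\tau)\le\sigma-\log\frac32+o(1)$. On the other hand,
\[
\Big|m(-\tau)-\int U(x,-\tau)\Gamma_{3\tau/2}(x)\,dx\Big|\le3S(1-\beta_{3\tau/2})\to0.
\]
In similarity variables, these two facts say that
\[
\int w(y,\sigma)\Gamma_{3/2}(y)\,dy\le-\log\frac32+o(1).
\]
But $\int\Gamma_{3/2}^2\,\rho^{-1}<+\infty$, so the left hand side tends to $0$ by \eqref{ode} and the Cauchy--Schwarz inequality. This contradiction proves \eqref{large}.

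\emph{Step 5. Conclusion.}
By \eqref{bad}, \eqref{large} and Lemma \ref{MM}(i), we have $M>2-\eps$ on a subset of $[\eps S,S]$ of measure at least $(1-4\eps)S$. In view of \eqref{eps}, this contradicts \eqref{mass}.
\end{proof}

\section{The estimate up to the boundary}\label{s4}

In this section $\om$ is smooth and bounded, $\nu$ is its outer normal, and $u$ solves \eqref{eq}, \eqref{low}, \eqref{dir}. By parabolic regularity, $u$ is smooth in $\overline\om\times(0,T)$. We first deduce from Theorem \ref{T1} a universal bound on the Dirichlet integral.

\begin{lemma}\label{H1}
If $0<\theta<1$ and $[t_1-3\theta,t_1+3\theta]\subset(0,T)$, then
\[
\int_{t_1-\theta}^{t_1+\theta}\int_\om|\nabla u|^2\le C(\om,K,\theta).
\]
\end{lemma}

\begin{proof}
For $|t-t_1|\le2\theta$ let
\[
X(t)=e+\int_\om(u_t^2+|\nabla u|^2)+\int_{\pa\om}u_\nu^2.
\]
We claim that
\begin{equation}\label{logX}
|u(\cdot,t)|\le C\log X(t)\qquad\text{in }\om.
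\end{equation}
As in the elliptic case (see e.g.\ \cite{Bah}), the point is that an $L^2$ bound on $u_\nu$ prevents concentration at the boundary.

Fix $t$ and write $u=u_1+u_2$, where $-\Delta u_1=e^u$, $\Delta u_2=u_t$, and $u_1=u_2=0$ on $\pa\om$. Since $\|u_2\|_{H^2}\le C\sqrt X$, we have
\[
|u_2(x)|\le C\sqrt{X\,d(x)},\qquad\|\pa_\nu u_1\|_{L^2(\pa\om)}\le C\sqrt X.
\]
Let $p\in\pa\om$ and $r=\kappa/X$, with $\kappa=\kappa(\om)$ small, and write $\om^r=\om\cap B_r(p)$. Let $G$ and $\omega$ be as in Lemma \ref{known}(d). Then
\[
c\int_{\om^r}e^u\le\int_\om e^u\omega=\int_{\pa\om\cap B_{3r}(p)}|\pa_\nu u_1|\le C\sqrt\kappa.
\]
For $x\in\om^{r/2}$ we have $G(x,\cdot)\le C\omega$ on $\om\cap\pa B_r(p)$. By the maximum principle, the same holds in $\om\setminus\om^r$. Therefore
\begin{equation}\label{rep}
u(x)\le C+C\int_{\om^r}\log\frac{2r}{|x-x'|}\,e^{u(x')}dx',\qquad x\in\om^{r/2}.
\end{equation}
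Let $\mu_0=\int_{\om^r}e^u$, and choose $\kappa$ so that $2C\mu_0\le1$, with $C$ as in \eqref{rep}. Jensen's inequality, used as in \cite{BM}, gives
\[
e^{2u(x)}\le C\int_{\om^r}\frac{2r}{|x-x'|}\,\frac{e^{u(x')}}{\mu_0}\,dx',\qquad\text{hence}\qquad\int_{\om^{r/2}}e^{2u}\le Cr^2.
\]
Now take $x\in\om^{r/4}$ in \eqref{rep}. The integral over $\om^{r/2}$ is bounded by the Cauchy--Schwarz inequality, and elsewhere the logarithm is at most $\log8$. Thus $u\le C$ where $d<\kappa/(4X)$. At all other points, Theorem \ref{T1} with $C_1=2$ gives $u\le C\log X$. Since $u\geq-K$, this proves \eqref{logX}.

Next, $\int_\om e^u=\int_\om u_t-\int_{\pa\om}u_\nu\le C\sqrt X$. By \eqref{logX},
\[
\int_\om|\nabla u|^2=\int_\om u(e^u-u_t)\le C\sqrt X\log X\le CX^{3/4}.
\]
So $F=\int_\om(\frac12|\nabla u|^2-e^u)$ satisfies $|F|\le CX^{3/4}$, and $F'=-\int_\om u_t^2$. Multiplying \eqref{eq} by $\tilde\nu\cdot\nabla u$, where $\tilde\nu$ is a smooth extension of $\nu$, we obtain the Rellich estimate
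\[
\int_{\pa\om}u_\nu^2\le C\int_\om(u_t^2+|\nabla u|^2+e^u).
\]
Altogether, $X\le-CF'+CX^{3/4}$. Let $\eta(t)$ be a cutoff function supported in $|t-t_1|<2\theta$ and equal to $1$ for $|t-t_1|\le\theta$. Multiplying by $\eta^4$ and integrating by parts,
\[
\int_0^T\eta^4X\,dt\le C\int_0^T\eta^3X^{3/4}dt\le C\Big(\int_0^T\eta^4X\,dt\Big)^{3/4}.
\]
The lemma follows.
\end{proof}

We also need a weighted Poincar\'e inequality.

\begin{lemma}\label{WP}
There is an absolute constant $C$ such that, for every compactly supported Lipschitz function $z$ on $\R^2$ and a suitable $\gamma=\gamma(z)\in\R$,
\[
\int(1+|y|^4)(z-\gamma)^2\rho\le C\,P[z].
\]
\end{lemma}

\begin{proof}
Let $\gamma$ be the mean of $z$ on $B_6\setminus B_5$, and let $f=z-\gamma$. Integrating ${\rm div}(f^2|y|^2y\rho)$ and using Young's inequality,
\[
\int\Big(\frac14|y|^4-4|y|^2\Big)f^2\rho\le4P[z].
\]
So it is enough to bound $\int_{B_5}f^2$. For compactly supported $\varphi$ we have $\int\varphi^2=-\int\varphi\,y\cdot\nabla\varphi$, hence $\int\varphi^2\le\int|y|^2|\nabla\varphi|^2$. Apply this to $\varphi=\zeta f$, where $\zeta\in C_c^\infty(B_6)$ equals $1$ on $B_5$, and use the Poincar\'e inequality in $B_6\setminus B_5$.
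\end{proof}

Extend $u$ by zero outside $\om$, and define $v,w$ by \eqref{sim} with $U=u$. For the ODE solution one has $v=s$. The next lemma shows that near $\pa\om$ the growth is strictly slower.

\begin{lemma}\label{slow}
There are $\delta,s_1,C_4>0$, depending only on $\om,K,t_*$, with $\delta^2\le t_*/2$, such that
\[
\|v(\cdot,s)\|\le C_4s^{5/6}\qquad\text{for all }s\ge s_1,
\]
whenever $a\in\om$, $d(a)\le2\delta$ and $t_*/2\le t_0<T$.
\end{lemma}

\begin{proof}
Let $\om_s=e^{s/2}(\om-a)$. Let $q=v_s+\frac12y\cdot\nabla v$, which is $e^{-s}u_t$ in the new variables. Put
\begin{gather*}
D=\|q\|^2+P[v],\qquad\mu=\int_{\om_s}e^w\rho,\qquad b=\int_{\om_s}|y|^2e^w\rho,\\
J=\frac12\|\nabla v\|^2-\mu=\frac1{4\pi}\int_\om\Big(\frac12|\nabla u|^2-e^u\Big)e^{-\frac{|x-a|^2}{4(t_0-t)}}dx.
\end{gather*}
Note that $\|v_s\|^2\le2D$. We work with $s\ge\bar s$, where $\bar s\ge16$ is large and depends only on $\om$ and $t_*$. In particular we require that $e^{-\bar s}<t_*/2$ and that $\om$ has exterior tangent discs of radius $e^{-\bar s/2}$. The constants in Steps 1 and 2 are absolute.

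\emph{Step 1. A differential inequality.}
Differentiate the second expression for $J$. No boundary term appears, because $u_t=0$ on $\pa\om$. We obtain
\[
J'(s)=-\|q\|^2+\frac12\int q\,(y\cdot\nabla v)\rho-\frac18P[v]+\frac14b\le-\frac1{24}D+\frac14b.
\]
Let $z=(v-s/4)^+$, which is supported in $\om_s$, and let $\gamma=\gamma(z)$ be given by Lemma \ref{WP}. At each point, either $z\ge s/4$ or $e^w\le e^{-s/2}$. Hence
\begin{equation}\label{split}
e^w\le\frac4s\,ze^w+e^{-s/2}.
\end{equation}
Testing $e^w=v_s-\cL v$ with $|y|^2z\rho$, we get
\[
\int|y|^2ze^w\rho=\int\big(|y|^2zv_s+|y|^2|\nabla z|^2+2z\,y\cdot\nabla z\big)\rho\le C(D+\gamma^2).
\]
Therefore
\begin{equation}\label{J}
J'\le-\frac1{24}D+\frac Cs(D+\gamma^2)+e^{-s/2}.
\end{equation}

\emph{Step 2. A lower bound for $J$.}
Testing instead with $z\rho$, and using \eqref{split},
\[
\mu\le\frac4s\big(\|\nabla v\|^2+\sqrt{2D}\,\|z\|\big)+1.
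\]
Since $z\le s+w^+$ and $(w^+)^4\le24e^w$, we also have $\|z\|\le s+C\mu^{1/4}$.

Suppose that $J(s)\le0$, that is, $\|\nabla v\|^2\le2\mu$. As $s\ge16$, we get $\mu\le C\sqrt D(1+\mu^{1/4})+2$. Thus
\[
-J\le\mu\le C(1+D^{2/3}),\qquad\gamma^2\le C(\|z\|^2+D)\le C(s^2+D).
\]
For $\bar s$ large, \eqref{J} now shows that $Y=-J$ satisfies
\[
Y'\ge cY^{3/2}-Cs\qquad\text{whenever }Y\ge0.
\]
Let $A$ be a large absolute constant. Where $Y>As^{2/3}$ we have $Y'\ge\frac c2Y^{3/2}>(As^{2/3})'$. So if $Y>As^{2/3}$ at some $s$, this persists, and $Y$ becomes infinite at a finite value of $s$. This is impossible, since $J$ is finite on $[\bar s,+\infty)$. Hence
\begin{equation}\label{Jlow}
J(s)\ge-As^{2/3}\qquad\text{for }s\ge\bar s.
\end{equation}

\emph{Step 3. Continuation.}
Let $c_0=\frac14e^{-9/4}$ and consider the condition
\begin{equation}\label{star}
\rho\big(\{v(\cdot,s)\le s/4\}\big)\ge c_0.
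\end{equation}
When it holds, $z$ vanishes on a set of $\rho$-measure at least $c_0$, and Lemma \ref{WP} gives $\gamma^2\le CD$. For $\bar s$ large, \eqref{J} then becomes
\begin{equation}\label{Jgood}
J'\le-\frac1{48}D+e^{-s/2}.
\end{equation}
This fixes $\bar s$. Choose $\theta>0$ with $12\theta<t_*$ and $4\theta\le e^{-\bar s}$. By Lemma \ref{H1} with $t_1=t_0-3\theta$, there is $s_0$ with $2\theta\le e^{-s_0}\le4\theta$ such that $u(\cdot,t_0-e^{-s_0})$ is bounded in $H_0^1(\om)$. Thus $J(s_0)\le C$ and $\|v(\cdot,s_0)\|\le C$, with $C=C(\om,K,t_*)$.

If \eqref{star} holds on $[s_0,s)$, then \eqref{Jlow} and \eqref{Jgood} give $\int_{s_0}^sD\le Cs^{2/3}$. Consequently
\begin{equation}\label{56}
\|v(\cdot,s)\|\le C+\Big(2s\int_{s_0}^sD\Big)^{1/2}\le C_4s^{5/6},\qquad C_4=C_4(\om,K,t_*).
\end{equation}
Choose $s_1\ge\log\frac1{2\theta}$ with $C_4s_1^{5/6}\le s_1/16$, and set $2\delta=e^{-s_1/2}$. Then $\delta^2\le t_*/2$.

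Let $d(a)\le2\delta$. For $s_0\le s\le s_1$, the set $B_3\setminus\om_s$ contains a unit disc, so \eqref{star} holds. Let $s^*\ge s_1$ be the supremum of those $s$ such that \eqref{star} holds on $[s_0,s]$, and suppose $s^*<+\infty$. By \eqref{56} and continuity, $\|v(\cdot,s)\|\le s/8$ for $s$ near $s^*$. For such $s$, Chebyshev's inequality gives $\rho(\{v>s/4\})\le\frac14$, so \eqref{star} holds beyond $s^*$. Hence $s^*=+\infty$, and \eqref{56} holds for all $s\ge s_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
Let $x_1\in\om$ with $d(x_1)\le\delta$, and let $t_*\le t_1<T$. We bound $u(x_1,t_1)$. Let $C_3$ be given by Lemma \ref{vis} for $C_0=\log4$. We may assume that
\[
u(x_1,t_1)>\max\{s_1,\ C_3+1,\ 2\log(2/\delta)\}.
\]
For $t\le t_1$ put $\ell(x,t)=\delta-\max\{|x-x_1|,\sqrt{t_1-t}\}$. Let $(a,t_0)$ maximize $u+2\log\ell$ on $\{\ell>0\}$, and let $S=u(a,t_0)$. Then
\[
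S\ge u(x_1,t_1),\qquad\ell(a,t_0)e^{S/2}\ge\delta e^{u(x_1,t_1)/2}>2.
\]
In particular $a\in\om$, $d(a)\le2\delta$ and $t_0\ge t_*/2$. In the cylinder $Q$ of Lemma \ref{vis} we have $\ell\ge\frac12\ell(a,t_0)$, and so $u\le S+\log4$. Lemmas \ref{vis} and \ref{slow} give
\[
C_3^{-1/2}(S-C_3)\le\|v(\cdot,S+1)\|\le C_4(S+1)^{5/6}.
\]
Hence $u(x_1,t_1)\le S\le C$, which is the second estimate of the theorem. The first follows by applying Theorem \ref{T1} at the points where $d(x)>\delta$.
\end{proof}

\section{Sharpness of the inequality \eqref{main}}\label{s5}

The solution $u=-\log(T-t)$ shows that the first term in \eqref{main} cannot be improved, except for the additive constant. For the second term, consider the steady states
\[
u_\lambda(x)=\log\frac{8\lambda^2}{(1+\lambda^2|x|^2)^2},\qquad\lambda\to+\infty,
\]
for which $T=+\infty$. In $\om=B_1$ we have $u_\lambda(0)=2\log\lambda+O(1)$, and \eqref{low} holds with $K=2\log\lambda+O(1)$. So \eqref{main} fails for every $C_1<1$, and no estimate holds without \eqref{low}.

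Moreover, $u_\lambda\ge0$ in $B_r$ for $r=\lambda^{-1/2}$, while $u_\lambda(0)=4\log\frac1r+O(1)$. Hence the coefficient $2(1+C_1)$ cannot be replaced by a number smaller than $4$. In particular, the bound
\[
e^{u(x,t)}\le C\big(d(x)^{-2}+t^{-1}+(T-t)^{-1}\big),
\]
which would be the literal analogue of the estimates of \cite{PQS}, is false even for nonnegative solutions.

Finally, the dimension matters. For $3\le N\le9$, the Dirichlet problem for $-\Delta u=e^u$ in the ball of radius $\sqrt{2(N-2)}$ in $\R^N$ has a sequence of positive solutions with $u_n(0)\to+\infty$ (\cite{JL}). These violate both Theorem \ref{T1} and Theorem \ref{T2}.

\section{Appendix: Known results}

Part (a) below is the theorem of Chen and Li \cite{CL}. Part (b) consists of the Gaussian Poincar\'e inequality and a consequence of Trudinger's inequality. Parts (c) and (d) are standard kernel estimates; see for instance \cite{CZ}.

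\begin{lemma}\label{known}$\,$
\begin{itemize}
\item[(a)] If $-\Delta W=e^W$ in $\R^2$ and $\int e^W<+\infty$, then $\int e^W=8\pi$.
\item[(b)] Every Lipschitz function $f$ on $\R^2$ satisfies $\|f-\bar f\|^2\le2\|\nabla f\|^2$. If $f_n\to0$ in $H^1(B_1)$, then $e^{f_n}\to1$ in $L^1(B_1)$.
\item[(c)] Let $\Gamma_t(x)=\frac1{4\pi t}e^{-|x|^2/4t}$. Let $p_t$ be the Dirichlet heat kernel of $B_{1/2}$ with pole at $0$, extended by zero. Then $0\le p_t\le\Gamma_t$. The mass $\beta_t=\int p_t$ is nonincreasing in $t$, and $1-\beta_t\le Ce^{-c/t}$.
\item[(d)] Let $\om\subset\R^2$ be a smooth bounded domain. There are $C,c,r_0>0$ such that its Green function satisfies
\[
0\le G(x,x')\le C\log\Big(1+\frac{d(x)}{|x-x'|}\Big),
\]
and such that, for $p\in\pa\om$ and $r\le r_0$, the harmonic measure $\omega$ of $\pa\om\cap B_{3r}(p)$ satisfies $\omega\ge c$ in $\om\cap\overline B_r(p)$.
\end{itemize}
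\end{lemma}

\end{document}
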